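\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{mathpazo,microtype}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Leb}{\operatorname{Leb}}

\title{Statistical Properties of Jointly Integrable Perturbations of Toral Automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Every small smooth jointly integrable perturbation of an ergodic toral automorphism, conservative or not, has a unique physical measure. This measure mixes at a stretched exponential rate, satisfies the central limit theorem, and has linear response in every direction.
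\end{abstract}

\section{Introduction}

Given a diffeomorphism $f$ of $\T^d$, one would like to find an invariant probability $\mu$ for which
\begin{equation}\label{eq:cor}
\operatorname{Cor}^m_n(\varphi,\psi)=\int(\varphi\circ f^n)\,\psi\,dm-\int\varphi\,d\mu\int\psi\,dm \tag{$\star$}
\end{equation}
goes to zero, and to know how fast. For $m=\mu$ this is the rate of mixing. For $m=\Leb$ it is the rate at which a smooth initial distribution approaches $\mu$.

For Anosov diffeomorphisms of the torus, $\mu$ is the SRB measure and the rate is exponential \cite{Bow75}. For ergodic linear automorphisms, even those with eigenvalues of modulus one, Fourier series give an exponential rate \cite{Lin82} and the central limit theorem \cite{Leo60}.

Much less is known once a non-hyperbolic automorphism is perturbed. When the center has dimension two, Rodriguez Hertz \cite{RH05} and Argentieri and Ulliana \cite{AU26} proved that a conservative perturbation is either accessible or \emph{jointly integrable} (definition~\ref{def:ji}). In both cases it is ergodic, and by \cite{BW10} it has the Kolmogorov property. See also \cite{AV10} for the Bernoulli property. These arguments give no rate, and they do not apply to dissipative maps.

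The usual ways of estimating \eqref{eq:cor} for a nonlinear partially hyperbolic map use either nonzero center exponents \cite{Dol00,DL16} or the failure of joint integrability \cite{Dol98,Dol02}. A jointly integrable perturbation offers neither. It is topologically conjugate to the linear map \cite{RH05,Cor23}, but the conjugacy need not respect Lebesgue measure, so the linear results do not carry over. We solve the problem of finding $\mu$ and a rate for these maps, with no condition on the dimension of the center.

\begin{Thm}\label{main}
Let $A\in GL(d,\Z)$ be ergodic. There are $r\in\mathbb N$ and a $C^r$ neighborhood $\mathcal U$ of $A$ such that every jointly integrable $f\in\mathcal U$ has a unique Gibbs $u$-state $\mu$. The basin of $\mu$ has full volume. For $0<\alpha\le1$, for $\varphi,\psi\in C^\alpha$ and for $m\in\{\mu,\Leb\}$,
\[
|\operatorname{Cor}^m_n(\varphi,\psi)|\le Ce^{-c\sqrt n}\,\|\varphi\|_{C^\alpha}\|\psi\|_{C^\alpha},
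\]
where $C,c>0$ depend only on $A$ and $\alpha$. Real H\"older functions satisfy the central limit theorem with respect to $\mu$, possibly with zero variance.
\end{Thm}

Gibbs $u$-states are recalled in \S~\ref{sec:gibbs}. Every physical measure is one. Together with the dichotomy of \cite{RH05,AU26} the theorem gives:

\begin{Cor}
Let $A\in SL(d,\Z)$ be ergodic with two dimensional center. Every non-accessible conservative diffeomorphism which is $C^r$-close to $A$ mixes H\"older functions at rate $e^{-c\sqrt n}$ and satisfies the central limit theorem with respect to volume.
\end{Cor}

The same estimates also control arbitrary perturbations, accessible or not.

\begin{Thm}\label{response}
Given $\kappa\in\mathbb N$, one can choose $r$ and $\mathcal U$ so that the following holds for $f$ and $\mu$ as in theorem~\ref{main} and for $\varphi\in C^r$.
\begin{enumerate}[label=(\roman*)]
\item If $F$ is any diffeomorphism at small $C^r$ distance $\tau$ from $f$, then any two Gibbs $u$-states $\nu,\nu'$ of $F$ satisfy
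\[
|\nu(\varphi)-\nu'(\varphi)|\le C\tau^\kappa\|\varphi\|_{C^r}.
\]
\item If $f_\tau=f+\tau X+o(\tau)$ in $C^r$ and $\nu_\tau$ is any Gibbs $u$-state of $f_\tau$, then
\[
\lim_{\tau\to0}\frac{\nu_\tau(\varphi)-\mu(\varphi)}{\tau}=\sum_{n\ge0}\int D_{fx}(\varphi\circ f^n)\,X(x)\,d\mu(x).
\]
\end{enumerate}
\end{Thm}

The formula in (ii) is due to Ruelle for hyperbolic attractors \cite{Rue97}. Dolgopyat proved it at rapidly mixing elements of abelian Anosov actions \cite{Dol04}.

We do not prove that the exponent $1/2$ in theorem~\ref{main} is optimal. For accessible perturbations we prove only theorem~\ref{response}, and neither exact uniqueness nor a rate of mixing.

The proof has two steps. In \S~\ref{sec:linear} we make the $su$-foliation linear by a smooth change of coordinates. The idea is that of Rodriguez Hertz \cite{RH05}, who used Moser's method \cite{Mos90}, and it was extended to centers of any dimension by Correa \cite{Cor23}. We include a proof because we need the change of coordinates to be close to the identity.

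In these coordinates $f$ scatters a Fourier mode by an amount proportional to the hyperbolic part of its frequency. A mode with a tiny hyperbolic part therefore follows the linear dynamics until that part has size one. At that moment it loses a definite fraction of its weight. By Katznelson's lemma the wait is logarithmic in the frequency, so a frequency below $e^{\sqrt n}$ suffers about $\sqrt n$ losses in time $n$. Higher frequencies are paid for by the regularity of the observable. In \S~\ref{sec:escape} we build norms which record all this, and in \S~\ref{sec:main} and \S~\ref{sec:response} we deduce the theorems. Some examples are given in \S~\ref{sec:examples}.

\section{Preliminaries}

\subsection{Partial Hyperbolicity}\label{sec:ph}

Fix $A\in GL(d,\Z)$ ergodic, that is, with no root of unity as an eigenvalue. Write $\R^d=S\oplus Z\oplus U$ for the sums of the generalized eigenspaces with eigenvalues of modulus $<1$, $=1$ and $>1$. We decompose vectors as $v=v^s+v^c+v^u$ and we put $H=S\oplus U$. Note that $\|A^j|_Z\|\le C(1+|j|)^{d-1}$ for $j\in\Z$.

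Any $f$ which is $C^1$-close to $A$ is partially hyperbolic, with a splitting $E^s\oplus E^c\oplus E^u$ close to the linear one. It has invariant foliations $\W^s,\W^c,\W^u,\W^{cs},\W^{cu}$ \cite{HPS77}.

\begin{Def}\label{def:ji}
The map $f$ is \emph{jointly integrable} if some foliation is tangent to $E^s\oplus E^u$. Its leaves, the \emph{$su$-leaves}, are then saturated by $\W^s$ and by $\W^u$.
\end{Def}

We use two standard facts about regularity.

First, $A$ satisfies the bunching inequalities of every order. So, given $l$, there is a $C^{l+1}$ neighborhood of $A$ in which the leaves of the five foliations, and the local stable and unstable holonomies between center leaves, are $C^l$ with uniform bounds. See \cite{HPS77,PSW97,Wil13}, and \cite{RH05} for this setting.

Second, Journ\'e's lemma \cite{Jou88} concerns two transverse continuous foliations with uniformly $C^{l+1}$ leaves. A function which is uniformly $C^{l+1/2}$ along the leaves of both is $C^{l+1/2}$, with norm controlled by the bounds in the hypotheses.

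\subsection{Gibbs $u$-States}\label{sec:gibbs}

Let $F$ be a $C^2$ partially hyperbolic diffeomorphism. A \emph{Gibbs $u$-state} is an invariant probability whose conditional measures on unstable plaques are absolutely continuous. We need the following facts, from \cite{PS82} and \cite[\S~11.2]{BDV05}.
\begin{itemize}
\item Gibbs $u$-states exist.
\item For Lebesgue almost every $x$, all accumulation points of $\frac1n\sum_{i<n}\delta_{F^ix}$ are Gibbs $u$-states. So if there is only one, its basin has full volume.
\item The conditional densities satisfy
\[
\frac{\varrho(y)}{\varrho(x)}=\prod_{i\ge1}\frac{J^u(F^{-i}x)}{J^u(F^{-i}y)},
\]
where $J^u$ is the unstable Jacobian. In particular, for $F$ in a small $C^{k+1}$ neighborhood of $A$, the unstable plaques and the normalized densities on them are uniformly $C^k$.
\end{itemize}

\subsection{Frequencies}

Let $e_\xi(x)=e^{2\pi i\xi\cdot x}$ and let $B$ be the transpose of $A$, so that $e_\xi\circ A=e_{B\xi}$. We decompose frequencies as $\xi=\xi^s+\xi^c+\xi^u$ according to the moduli of the eigenvalues of $B$. Then $\xi^s$, $\xi^c$ and $\xi^u$ pair only with $S$, $Z$ and $U$ respectively. Choose norms and $\lambda>1$ with
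\[
|B\xi^s|\le\lambda^{-1}|\xi^s|,\qquad |B\xi^u|\ge\lambda|\xi^u|,\qquad|\xi|=\max\{|\xi^s|,|\xi^c|,|\xi^u|\}.
\]
The size of the hyperbolic part of $\xi$ is
\[
t=t(\xi)=\max\{|\xi^s|,|\xi^u|\}.
\]

\begin{lem}\label{katz}
There is $c>0$ such that $|\xi^u|\ge c|\xi|^{-d}$ for all $\xi\in\Z^d\setminus\{0\}$. In particular $H$ is dense in $\T^d$.
\end{lem}

\begin{proof}
Katznelson's lemma \cite[Lemma 3]{Kat71} applies to a $B$-invariant splitting $\R^d=V\oplus V'$ with no common eigenvalues and with $V\cap\Z^d=\{0\}$. It gives $\operatorname{dist}(\xi,V)\ge c|\xi|^{-\dim V}$ for nonzero integer $\xi$.

Take $V=\{\xi^u=0\}$. The orbit of a nonzero integer vector of $V$ would span a rational invariant subspace with all eigenvalues of modulus at most one. By Kronecker's theorem these would be roots of unity, so there is no such vector.
\end{proof}

\section{The $su$-Foliation is Linear}\label{sec:linear}

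\begin{thm}\label{normal}
Given $l$ there is $r$ such that the following holds for every $\varepsilon>0$. If $f$ is jointly integrable and $C^r$-close enough to $A$, then a diffeomorphism which is $\varepsilon$-close to the identity in $C^l$ conjugates $f$ to a map
\begin{equation}\label{eq:normal}
x\mapsto Ax+g(x),\qquad g:\T^d\to H,\qquad\|g\|_{C^l}\le\varepsilon.
\end{equation}
\end{thm}

In this section we assume, as we may, that $l\ge 3d+2$. We put $m=8l$ and $r=m+5$.

\subsection{Using Journ\'e to Get a Smooth Distribution}

The bundle $E^s\oplus E^u$ is the graph of a map $\sigma:\T^d\to\operatorname{Hom}(H,Z)$.

\begin{lem}\label{smooth}
For jointly integrable $f$ we have $\|\sigma\|_{C^m}\to0$ as $f\to A$ in $C^r$.
\end{lem}

\begin{proof}
Near a point $x$, let $\pi$ be the projection to $\W^c(x)$ along $su$-plaques. It is constant on stable and unstable plaques. On each center plaque it is a stable holonomy followed by an unstable one.

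Apply Journ\'e's lemma to $\W^c$ and $\W^s$ inside each leaf of $\W^{cs}$, and then to $\W^{cs}$ and $\W^u$. It follows that $\pi$ is $C^{m+2}$ with uniform bounds. Its derivative at $x$ is the identity on $E^c$, so $\ker D\pi=E^s\oplus E^u$ is uniformly $C^{m+1}$. Since $\|\sigma\|_{C^0}\to0$, interpolation finishes the proof.
\end{proof}

Fix a basis $(h_i)$ of $H$, write $\partial_i$ for the derivative along $h_i$, and put $\sigma_i=\sigma h_i$. The bracket of the fields $h_i+\sigma_i$ and $h_j+\sigma_j$ lies both in $Z$ and in the graph of $\sigma$, so it vanishes:
\begin{equation}\label{eq:flat}
\partial_i\sigma_j-\partial_j\sigma_i=D\sigma_i\cdot\sigma_j-D\sigma_j\cdot\sigma_i.
\end{equation}
These commuting fields are complete, so the $su$-leaves in $\R^d$ are graphs over all of $H$.

\subsection{Using the Dynamics to Rule Out Drift}

We say that $\sigma$ has \emph{no drift} if its leaves are graphs of functions of sublinear growth.

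\begin{lem}\label{drift}
The $su$-leaves of $f$ have no drift.
\end{lem}

\begin{proof}
Work in $\R^d$. Let $x,y$ lie in one $su$-leaf, with projections to $H$ at distance $T\ge2$. Stable and unstable leaves are graphs of small slope over $S$ and $U$. So the projections of $\W^s(x)$ and $\W^u(y)$ to $H$ meet. Both leaves lie in one graph over $H$, hence they meet at a point $z$, at distance $O(T)$ from $x$ and from $y$.

For some $n=O(\log T)$ we have $|f^nx-f^nz|\le1$. Since $f-A$ is bounded,
\[
|(x-z)^c|\le C\sum_{j=0}^n\|A^{-j}|_Z\|=O(\log^dT).
\]
The same argument for $f^{-1}$ bounds $(y-z)^c$.
\end{proof}

\subsection{Using Moser to Straighten the Leaves}

\begin{proof}[Proof of Theorem~\ref{normal}]
We first describe one step of an iteration. Suppose that $\sigma$ satisfies \eqref{eq:flat} and has no drift. Write $\xi_i=\xi\cdot h_i$. By lemma~\ref{katz}, $\sum_j\xi_j^2\ge c|\xi|^{-2d}$ for nonzero integer $\xi$. Given $N\ge1$, define $u:\T^d\to Z$ by
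\[
u=-\sum_{0<|\xi|\le N}\frac{\sum_j\xi_j\hat\sigma_j(\xi)}{2\pi i\sum_j\xi_j^2}\,e_\xi.
\]
With $a=2d+1$ we have $\|u\|_{C^{j+1}}\le CN^a\|\sigma\|_{C^j}$ for $0\le j\le m$.

Assume that $\|u\|_{C^2}$ and $\|\sigma\|_{C^1}$ are small. Then $\Psi=\mathrm{id}+u$ is a diffeomorphism. It sends the graph of $\sigma$ to the graph of $\sigma'$, where
\[
\sigma_i'\circ\Psi=\sigma_i+\partial_iu+Du\cdot\sigma_i.
\]
The new distribution is integrable and has no drift. For $0<|\xi|\le N$, the Fourier coefficient of $\sigma_i+\partial_iu$ at $\xi$ is
\[
\frac{\sum_j\xi_j\bigl(\xi_j\hat\sigma_i(\xi)-\xi_i\hat\sigma_j(\xi)\bigr)}{\sum_j\xi_j^2},
\]
which is $O(|\xi|^d\|\sigma\|_{C^0}\|\sigma\|_{C^1})$ by \eqref{eq:flat}. So $\sigma'_i=\hat\sigma_i(0)+E_i$ with
\[
\|E_i\|_{C^0}\le C\bigl(N^a\|\sigma\|_{C^0}\|\sigma\|_{C^1}+N^{d-m}\|\sigma\|_{C^m}\bigr).
\]
If we had $|\hat\sigma_i(0)|>\|E_i\|_{C^0}$, the orbits of $h_i+\sigma'_i$ would move in $Z$ at linear speed, which is excluded. This gives the first of the following inequalities. The second comes from the usual tame bounds for products, compositions and inverses:
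\begin{align*}
\|\sigma'\|_{C^0}&\le C\bigl(N^a\|\sigma\|_{C^0}\|\sigma\|_{C^1}+N^{d-m}\|\sigma\|_{C^m}\bigr),\\
1+\|\sigma'\|_{C^m}&\le CN^a(1+\|\sigma\|_{C^m}).
\end{align*}

Now suppose that $\|\sigma\|_{C^0}\le\delta$ and $1+\|\sigma\|_{C^m}\le\delta^{-1}$ with $\delta$ small, and choose $N^a=\delta^{-1/4}$. Interpolation gives $\|\sigma\|_{C^j}\le C\delta^{1-2j/m}$, and hence $\|u\|_{C^{l+1}}\le C\delta^{1/2}$. Since $m\ge12a$,
\[
\|\sigma'\|_{C^0}\le C\bigl(\delta^{7/4-2/m}+\delta^{7/4}\bigr)\le\delta^{3/2},\qquad
1+\|\sigma'\|_{C^m}\le C\delta^{-5/4}\le\delta^{-3/2}.
\]
So the step can be repeated with $\delta^{3/2}$ in place of $\delta$.

By lemmas~\ref{smooth} and~\ref{drift} we can start with $\delta$ as small as we like. The compositions of the maps $\Psi$ converge in $C^l$ to a diffeomorphism which is $O(\delta^{1/2})$-close to the identity and sends $E^s\oplus E^u$ to $H$.

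In the new coordinates $f=A+g$ preserves $H$, so $g^c$ is constant along $H$. As $H$ is dense, $g^c$ is constant. Since $A-\mathrm{id}$ is invertible on $Z$, conjugating by a small translation makes $g^c=0$.
\end{proof}

\section{Frequencies Escape}\label{sec:escape}

From now on $f$ has the form \eqref{eq:normal}, and we write $Kv=v\circ f$. Unlabelled integrals are with respect to Lebesgue measure. Fix an integer $\kappa\ge2$. The other constants are chosen in this order:
\begin{enumerate}
\item an integer $p$, depending only on $A$;
\item $\Theta=p+2\kappa+d$, \ $k=4\Theta+2d+3$ \ and \ $l=k+\kappa+2$;
\item a large radius $R$;
\item a large time $n_*$ and a small $\varepsilon$.
\end{enumerate}
The norms below depend on an integer parameter $n\ge n_*$. The constants $C$ and $c$ never depend on $n$.

\subsection{Cells}

We partition $\Z^d$ into finite \emph{cells}. Each $\xi$ with $t(\xi)\le R$ is a cell by itself. For $i\ge0$, the \emph{cells of level $i$} are the intersections of the shell $\{2^iR<t\le2^{i+1}R\}$ with the cubes of the standard grid of side $2^i$. They have at most $2^{id}$ points.

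For a cell $Q$ of level $i$ put
\[
L_Q=\{\eta\in\Z^d:\ |\eta-B\xi|\le2^i\text{ for some }\xi\in Q\}.
\]

\begin{lem}\label{cells}
There are $C_1,C_2$, depending only on $A$, such that for all large $R$ the following holds. The set $L_Q$ meets at most $C_2$ cells, and $|\eta-B\xi|\le C_1t(\xi)/R$ for all $\eta\in L_Q$ and all $\xi\in Q$.
\end{lem}

\begin{proof}
For each $\xi\in Q$, the set $L_Q$ lies in a ball of radius $C_12^i\le C_1t(\xi)/R$ around $B\xi$. For large $R$ it follows that $t(\eta)/t(\xi)$ is bounded above and below on $L_Q$ in terms of $A$. So $L_Q$ meets only cells of level $i+O(1)$, and it meets $\{t\le R\}$ only if $i=O(1)$.
\end{proof}

\subsection{Weights}

Since $B$ may have Jordan blocks of modulus one, we measure the center with
\[
|\xi|_n=c\,n^{-d}\sup_{j\ge0}e^{-j/n}|B^j\xi^c|.
\]
For a suitable $c>0$ this seminorm satisfies
\[
c\,n^{-d}|\xi^c|\le|\xi|_n\le|\xi^c|,\qquad|B\xi|_n\le e^{1/n}|\xi|_n.
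\]
Put $b(\xi)=\max\{|\xi^s|,|\xi|_n\}$ and consider the cone $\mathcal C=\{|\xi^u|>b(\xi)\}$. Let $j(\xi)$ be the least $j\ge0$ with $|B^j\xi^u|\ge1$, and let $j(0)=\infty$. Let $J=\lceil\sqrt n\rceil$. For $p\le q\le p+\kappa$ and $0\le\theta\le\Theta$ define
\begin{gather*}
w(\xi)=\begin{cases}(1+t)^{p}&\text{if }|\xi^s|\ge|\xi^u|,\\(1+t)^{-q}&\text{if }|\xi^s|<|\xi^u|,\end{cases}
\qquad
\rho(\xi)=\begin{cases}1&\text{if }\xi\in\mathcal C,\\1+b(\xi)&\text{if }\xi\notin\mathcal C,\end{cases}\\
\ell(\xi)=\frac{\min\{j(\xi),J\}}{J},\qquad W=w\,\rho^\theta\,2^{\ell}.
\end{gather*}

The factor $w$ is an escape function of the kind used for Anosov maps \cite{BT07,FRS08}. It gives almost no gain when $t$ is small. There the factor $2^\ell$ counts down the waiting time, and $\rho^\theta$ pays for the waits longer than $J$.

Outside $\mathcal C$ we have $t\le b$, and inside $\mathcal C$ we have $b<t$. Hence
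\begin{equation}\label{eq:size}
|\xi|\le Cn^dt\ \text{ in }\mathcal C,\qquad\qquad 1+t\le\rho\ \text{ and }\ |\xi|\le Cn^d\rho\ \text{ outside }\mathcal C.
\end{equation}

\begin{lem}\label{weights}
There are $\gamma<1$ and $c_0>0$, depending only on $A$, such that for any $p\ge1$ and for $R$ and $n_*$ large enough the following holds. For all $\xi,\omega\in\Z^d$, with $t=t(\xi)$,
\begin{align}
W(B\xi+\omega)&\le C(1+t+|\omega|)^{4\Theta}\,W(\xi),\label{eq:W1}\\
W(B\xi)&\le e^{\theta/n}\,2^{\ell(B\xi)-\ell(\xi)}\,(1-c_0\min\{t,1\})\,W(\xi),\label{eq:W2}\\
W(B\xi+\omega)&\le4\gamma^p\,W(\xi)\qquad\text{if $t>R$ and $|\omega|\le C_1t/R$.}\label{eq:W3}
\end{align}
\end{lem}

\begin{proof}
Write $\eta=B\xi+\omega$. We have $w(\eta)\le C(1+t+|\omega|)^p$ and $w(\xi)\ge(1+t)^{-q}$. Also
\[
\rho(\eta)\le1+b(\eta)\le3(1+b(\xi))(1+|\omega|)\le3(1+t)(1+|\omega|)\rho(\xi).
\]
This gives \eqref{eq:W1}, since $p+q+2\theta\le4\Theta$.

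If $|\xi^s|<|\xi^u|$, the same holds for $B\xi$ and $t(B\xi)\ge\lambda t$. If $|\xi^s|\ge|\xi^u|$, then $w(B\xi)\le(1+|B\xi^s|)^p\le(1+t/\lambda)^p$. In both cases
\[
\frac{w(B\xi)}{w(\xi)}\le\max\Bigl\{\frac{1+t}{1+\lambda t},\frac{1+t/\lambda}{1+t}\Bigr\}^p\le1-c_0\min\{t,1\}.
\]
Once $e^{1/n}\le\lambda$ we have $B\mathcal C\subset\mathcal C$, so $\rho(B\xi)\le e^{1/n}\rho(\xi)$. This gives \eqref{eq:W2}.

For \eqref{eq:W3} fix $1<\lambda'<\lambda$. For large $R$ we have $|\eta^s|\le t/\lambda'$, and also $|\eta^u|\ge\lambda't$ if $|\xi^s|<|\xi^u|$. The previous argument, with $\lambda'$ and $t\ge1$, gives $w(\eta)\le\gamma^pw(\xi)$ for $\gamma=(1+\lambda')/(2\lambda')$.

If $\xi\in\mathcal C$, then $b(\eta)\le(e^{1/n}+C_1/R)t<\lambda't$, so $\eta\in\mathcal C$. Otherwise $t\le b(\xi)$, and so $\rho(\eta)\le(e^{1/n}+C_1/R)\rho(\xi)$. In both cases $\rho(\eta)^\theta\le2\rho(\xi)^\theta$ for $R$ and $n_*$ large. Finally $1\le2^\ell\le2$.
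\end{proof}

We now fix $p$ so that $8C_2\gamma^p\le1/4$, and define
\[
\|v\|_{q,\theta}=\sum_{Q}\Bigl(\sum_{\xi\in Q}W(\xi)^2|\hat v(\xi)|^2\Bigr)^{1/2},
\]
where $Q$ runs over all cells. The norm increases with $\theta$ and decreases with $q$. From $(1+|\xi|)^{-q}\le W\le2(1+|\xi|)^{2\Theta}$ and from \eqref{eq:size} we get
\begin{gather}
\|v\|_{q,\theta}\le C\|v\|_{C^k},\qquad\Bigl|\int v\Bigr|\le\|v\|_{q,\theta},\qquad\Bigl|\int v\psi\Bigr|\le C\|v\|_{p,0}\|\psi\|_{C^p},\label{eq:basic}\\
\|\nabla v\|_{q+1,\theta-1}\le Cn^d\,\|v\|_{q,\theta}.\label{eq:grad}
\end{gather}

\subsection{Using Integration by Parts to Bound the Scattering}

Let $a_\xi(\omega)$ be the Fourier coefficients of $e^{2\pi i\xi\cdot g}$, and let $a^\psi_\xi(\omega)$ be those of $\psi\,e^{2\pi i\xi\cdot g}$. Then
\[
Ke_\xi=\sum_\omega a_\xi(\omega)e_{B\xi+\omega},\qquad\psi Ke_\xi=\sum_\omega a^\psi_\xi(\omega)e_{B\xi+\omega}.
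\]
Joint integrability enters through the next lemma, whose bounds do not involve $\xi^c$.

\begin{lem}\label{scatter}
If $\varepsilon$ is small and $t=t(\xi)\le2R(1+|\omega|)$, then
\[
|a_\xi(\omega)-\mathbf 1_{\omega=0}|\le C\varepsilon t\,(1+|\omega|)^{1-k},\qquad
|a^\psi_\xi(\omega)|\le C\|\psi\|_{C^k}(1+|\omega|)^{1-k}.
\]
Here $C$ may depend on $R$, but not on $\varepsilon$.
\end{lem}

\begin{proof}
As $g$ takes values in $H$, we have $\|\xi\cdot g\|_{C^k}\le C\varepsilon t$. This settles the case $\omega=0$.

For $\omega\ne0$ and $0\le s\le1$, consider the phase $(s\,\xi\cdot g(x)-\omega\cdot x)/|\omega|$. If $R\varepsilon$ is small, its gradient is bounded away from zero and bounded in $C^{k-1}$. Integrating by parts $k-1$ times,
\[
\Bigl|\int\psi\,e^{2\pi i(s\xi\cdot g-\omega\cdot x)}\,dx\Bigr|\le C\|\psi\|_{C^k}|\omega|^{1-k}.
\]
For $s=1$ this is the second bound. For the first one take $\psi=\xi\cdot g$ and use $e^{2\pi i\xi\cdot g}-1=2\pi i\int_0^1(\xi\cdot g)e^{2\pi is\xi\cdot g}\,ds$.
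\end{proof}

\subsection{Using Katznelson to Get a Contraction}

\begin{thm}\label{step}
Let $v,\psi\in C^k$ and $n\ge n_*$. Whenever the indices are in the allowed range,
\begin{enumerate}[label=(\alph*)]
\item $\|Kv\|_{q,\theta}\le e^{\theta/n}\|v\|_{q,\theta}$;
\item $\|Kv\|_{q,\theta}\le e^{-c/\sqrt n}\|v\|_{q,\theta+1/n}$ if $\int v=0$;
\item $\|\psi Kv\|_{q,\theta}\le C\|\psi\|_{C^k}\|v\|_{q,\theta}$.
\end{enumerate}
\end{thm}

\begin{proof}
The norm is a sum over cells, so we may assume that $\hat v$ is supported in a single cell $Q$.

\emph{Cells of level $i$.} By lemma~\ref{cells} and \eqref{eq:W3},
\[
\max_{L_Q}W\le4\gamma^p\min_QW.
\]
The operator $K$ has norm at most $2$ on $L^2$, and $L_Q$ meets at most $C_2$ cells. So the frequencies in $L_Q$ contribute at most $8C_2\gamma^p\|v\|_{q,\theta}\le\frac14\|v\|_{q,\theta}$ to $\|Kv\|_{q,\theta}$.

Any other frequency arises only as $B\xi+\omega$ with $\xi\in Q$ and $|\omega|>2^i$, and then $t(\xi)\le2R|\omega|$. By lemma~\ref{scatter}, \eqref{eq:W1} and Cauchy--Schwarz, these frequencies contribute at most
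\[
C\varepsilon\sum_{\xi\in Q}W(\xi)|\hat v(\xi)|\sum_{|\omega|>2^i}|\omega|^{2-k+4\Theta}
\le C\varepsilon\|v\|_{q,\theta}\sum_{|\omega|>2^i}|\omega|^{2-k+4\Theta+d/2}.
\]
The last sum is bounded by our choice of $k$. So for small $\varepsilon$ we get $\|Kv\|_{q,\theta}\le\frac12\|v\|_{q,\theta}$, which gives (a) and (b).

\emph{Single frequencies.} Let $v=e_\xi$ with $t\le R$. By lemma~\ref{scatter} and \eqref{eq:W1},
\[
\|Ke_\xi\|_{q,\theta}\le\sum_\omega|a_\xi(\omega)|W(B\xi+\omega)\le W(B\xi)+C\varepsilon t\,W(\xi).
\]
Take $\varepsilon$ so small that $C\varepsilon t\le\frac14c_0\min\{t,1\}$ for $t\le R$. Since $2^{\ell(B\xi)-\ell(\xi)}\ge\frac12$, inequality \eqref{eq:W2} gives
\begin{equation}\label{eq:low}
\|Ke_\xi\|_{q,\theta}\le e^{\theta/n}\,2^{\ell(B\xi)-\ell(\xi)}\bigl(1-\tfrac12c_0\min\{t,1\}\bigr)\|e_\xi\|_{q,\theta}.
\end{equation}
We always have $\ell(B\xi)\le\ell(\xi)$, so (a) follows. For (b) we have $\xi\ne0$, and there are three cases.
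\begin{itemize}
\item If $j(\xi)=0$, then $t\ge1$ and \eqref{eq:low} contains the factor $1-c_0/2$.
\item If $1\le j(\xi)\le J$, then $j(B\xi)=j(\xi)-1$ and \eqref{eq:low} contains the factor $2^{-1/J}$.
\item If $j(\xi)>J$, then $|\xi^u|<\lambda^{-J}$, so $|\xi|\ge c\lambda^{J/d}$ by lemma~\ref{katz}. For $n_*$ large this gives $b(\xi)\ge cn^{-d}|\xi|\ge e^{c\sqrt n}$. Hence $\xi\notin\mathcal C$ and
\[
\|e_\xi\|_{q,\theta}=\rho(\xi)^{-1/n}\|e_\xi\|_{q,\theta+1/n}\le e^{-c/\sqrt n}\|e_\xi\|_{q,\theta+1/n}.
\]
\end{itemize}
In each case we gain a factor $e^{-c/\sqrt n}$. For $n_*$ large it absorbs $e^{\theta/n}$, after reducing $c$.

For (c) repeat the two computations with $a_\xi^\psi$ in place of $a_\xi$, using that $\psi K$ has norm at most $2\|\psi\|_{C^0}$ on $L^2$.
\end{proof}

Write $Pv=v-\int v$. The operator $P$ does not increase any of our norms, and $PK=PKP$. Applying (b) $n$ times, we obtain
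\begin{equation}\label{eq:decay}
\|PK^nv\|_{q,\theta}\le e^{-c\sqrt n}\,\|v\|_{q,\theta+1}\qquad(0\le\theta\le\Theta-1).
\end{equation}

\section{Proof of Theorem~\ref{main}}\label{sec:main}

By theorem~\ref{normal} it is enough to treat maps of the form \eqref{eq:normal}. Indeed, the change of coordinates preserves Gibbs $u$-states and H\"older classes, and its Jacobian can be absorbed in $\psi$. All the decay estimates below are trivial for $n<n_*$.

\subsection{Constructing the Measure}

By \eqref{eq:basic} and \eqref{eq:decay},
\begin{equation}\label{eq:leb}
\Bigl|\int(K^n\varphi)\psi-\int K^n\varphi\int\psi\Bigr|\le Ce^{-c\sqrt n}\|\varphi\|_{C^k}\|\psi\|_{C^p}.
\end{equation}
For $\psi=|\det Df^{-1}|$ the left hand side is $|\int K^{n+1}\varphi-\int K^n\varphi|$. So $f^n_*\Leb$ converges weakly to an invariant probability $\mu$, and after reducing $c$,
\begin{equation}\label{eq:mu}
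\Bigl|\int K^n\varphi-\mu(\varphi)\Bigr|\le Ce^{-c\sqrt n}\|\varphi\|_{C^k}.
\end{equation}
Together, \eqref{eq:leb} and \eqref{eq:mu} bound \eqref{eq:cor} for $m=\Leb$ and $C^k$ observables.

By theorem~\ref{step}(a), $K$ does not increase $\|\cdot\|_{p,0}$. Since $\mu(v)=\lim_i\int K^iv$, we get
\begin{equation}\label{eq:mubound}
|\mu(v)|\le\|v\|_{p,0}\qquad(v\in C^k)
\end{equation}
for every value of the parameter $n$.

\subsection{Mixing and the Central Limit Theorem}

\begin{lem}\label{multiple}
Let $\varphi_0,\dots,\varphi_s\in C^k$ and $n_0\le\dots\le n_s$, and put $Y_j=\varphi_j\circ f^{n_j}$. Suppose that $n_i-n_{i-1}=n+1$ and $n_s-n_0\le L(n+1)$. Then
\[
\Bigl|\mu\Bigl(\prod_jY_j\Bigr)-\mu\Bigl(\prod_{j<i}Y_j\Bigr)\mu\Bigl(\prod_{j\ge i}Y_j\Bigr)\Bigr|\le C(s,L)\,e^{-c\sqrt n}\prod_j\|\varphi_j\|_{C^k}.
\]
\end{lem}

\begin{proof}
Multiplying the functions which share a time, we may assume that the times are distinct. We may also assume that $n_0=0$ and $\|\varphi_j\|_{C^k}=1$.

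The function $V=\prod_{j\ge i}\varphi_j\circ f^{n_j-n_i}$ is obtained from $\varphi_s$ by applying $K$ at most $L(n+1)$ times and operators $\varphi_jK$ at most $s$ times. By theorem~\ref{step}(a) and (c), $\|V\|_{p,1}\le C(s,L)$. By \eqref{eq:decay}, $K^nV=z+v$ with $z$ a constant and $\|v\|_{p,0}\le C(s,L)e^{-c\sqrt n}$.

Now $\prod_jY_j=TK^nV$, where $T$ is a product of copies of $K$ and of the operators $\varphi_jK$ with $j<i$, and $T1=\prod_{j<i}Y_j$. The norm of $T$ for $\|\cdot\|_{p,0}$ is at most $C^s$. So \eqref{eq:mubound} gives
\[
\mu(TK^nV)=z\,\mu(T1)+O(\|v\|_{p,0}),\qquad\mu(V)=z+O(\|v\|_{p,0}).\qedhere
\]
\end{proof}

The case $s=1$ bounds \eqref{eq:cor} for $m=\mu$ and $C^k$ observables. For $C^\alpha$ observables of norm one, mollify at scale $\delta$. For both choices of $m$ this gives the bound $C(\delta^\alpha+\delta^{-2k}e^{-c\sqrt n})$, and we take $\delta=e^{-c\sqrt n/(4k)}$.

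For the central limit theorem we use cumulants, as in the linear case \cite{Leo60}. Let $\varphi\in C^k$ be real with $\mu(\varphi)=0$, and put $S_n\varphi=\sum_{i<n}\varphi\circ f^i$.

The joint cumulant of $\varphi\circ f^{n_0},\dots,\varphi\circ f^{n_s}$ is a polynomial in the moments of subfamilies. It vanishes if all these moments factor across a fixed splitting of the family into two nonempty parts. Split at the largest gap $G$ between consecutive times. By lemma~\ref{multiple} with $L=s$, the cumulant is $O(e^{-c\sqrt G})$.

Summing over the times, every cumulant of $S_n\varphi$ is $O(n)$. So the cumulants of $S_n\varphi/\sqrt n$ of order at least three go to zero, and $S_n\varphi/\sqrt n$ converges in law to a centered Gaussian with variance
\[
\mu(\varphi^2)+2\sum_{i\ge1}\mu(\varphi\cdot\varphi\circ f^i).
\]
A $C^\alpha$ function is a limit in $C^{\alpha/2}$ of smooth ones. By the decay of correlations, the variance above is continuous on $C^{\alpha/2}$, and $\mu((S_n\varphi)^2)\le Cn\|\varphi\|^2_{C^{\alpha/2}}$ when $\mu(\varphi)=0$. So the conclusion extends to H\"older functions.

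\subsection{Uniqueness of the Gibbs $u$-State}

For $a=0,\dots,\kappa$ put
\[
\|v\|_{(a)}=\|v\|_{p+\kappa-a,\;p+\kappa+d+a}.
\]
These norms increase with $a$. For $a\ge1$, inequalities \eqref{eq:grad} and \eqref{eq:decay} give
\begin{equation}\label{eq:scale}
\|\nabla v\|_{(a-1)}\le Cn^d\|v\|_{(a)},\qquad\|PK^nv\|_{(a-1)}\le e^{-c\sqrt n}\|v\|_{(a)}.
\end{equation}
We state the next lemma for perturbations of $f$, since that will be needed in \S~\ref{sec:response}.

\begin{lem}\label{pairing}
Let $F=f+\tau X$ with $X:\T^d\to\R^d$, $\|X\|_{C^{k+1}}\le1$ and $0\le\tau\le n^{-d-2}$. Let $\nu$ be a Gibbs $u$-state of $F$. Then for $0\le s\le1$ and $\psi,v\in C^k$,
\[
\Bigl|\int\psi\cdot v\circ(f+s\tau X)\,d\nu\Bigr|\le Cn^C\|\psi\|_{C^k}\|v\|_{(0)}.
\]
In particular $|\nu(v)|\le Cn^C\|v\|_{(0)}$.
\end{lem}

\begin{proof}
Choose norms on $\R^d$ for which $A$ contracts $S$, and expands $U$ by a factor larger than $\max\{1,\|A|_Z\|\}$. Fix a small $\beta>0$ depending only on $A$. For any vector $y$ we have $(Df\,y)^c=Ay^c$. So for a large constant $L$, and for $\varepsilon$ small and $n_*$ large, the cone
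\[
|y^s|\le\beta|y^u|,\qquad|y^c|\le L\tau|y^u|
\]
is invariant under the derivatives of all the maps $f+s\tau X$. In particular it contains the unstable bundle of $F$.

Assume $\|\psi\|_{C^k}=1$. By a partition of unity and \S~\ref{sec:gibbs}, the measure $(f+s\tau X)_*(\psi\nu)$ is an average of measures $\chi=\zeta_*(\varrho\,dy)$ of the following kind. The function $\varrho$ is compactly supported in the unit ball of $U$, and $\zeta$ maps that ball to a disc tangent to the cone. The $C^k$ norm of $\varrho$, the $C^{k-1}$ norm of $D\zeta$ and the inverse of $(D\zeta)^u$ are bounded by $C$.

Let $\xi\in\mathcal C$. Then $|\xi^s|\le|\xi^u|=t$ and $|\xi^c|\le Cn^dt$. Since $\beta$ and $\tau n^d$ are small, the phase $\xi\cdot\zeta/t$ has gradient bounded away from zero. Its derivatives of orders $1$ to $k$ are $O(n^d)$. Integration by parts gives
\[
|\chi(e_\xi)|\le Cn^C(1+t)^{1-k}.
\]
For the weight $W$ of $\|\cdot\|_{(0)}$ we have $W(\xi)\ge(1+t)^{-p-\kappa}$, and $k-1\ge p+\kappa+d$.

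If $\xi\notin\mathcal C$, we use $|\chi(e_\xi)|\le C$, and $W(\xi)\ge(1+t)^d$ by \eqref{eq:size}.

In both cases $|\chi(e_\xi)|\le Cn^C(1+t)^{-d}W(\xi)$. Since $\sum_{\xi\in Q}(1+t)^{-2d}\le1$ for every cell $Q$, Cauchy--Schwarz gives $|\chi(v)|\le Cn^C\|v\|_{(0)}$.

The last claim is the case $s=1$, $\psi=1$, because $\nu$ is $F$-invariant.
\end{proof}

Let $\nu$ be a Gibbs $u$-state of $f$. With $\tau=0$ the lemma applies for every $n\ge n_*$. So for $\varphi\in C^k$,
\[
\nu(\varphi)=\nu(K^n\varphi)=\int K^n\varphi+O\bigl(n^Ce^{-c\sqrt n}\bigr)\longrightarrow\mu(\varphi).
\]
Hence $\mu$ is the only Gibbs $u$-state, and its basin has full volume by \S~\ref{sec:gibbs}. This proves theorem~\ref{main}. \qed

\section{Proof of Theorem~\ref{response}}\label{sec:response}

The change of coordinates of theorem~\ref{normal} is $C^{k+\kappa+2}$. So, after multiplying $\tau$ by a constant, we may assume that $f$ has the form \eqref{eq:normal} and that $F=f+\tau X$ with $\|X\|_{C^{k+\kappa+1}}\le1$. Put
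\[
N=\lceil|\log\tau|^3\rceil.
\]
For small $\tau$ we have $N\ge n_*$, $\tau\le N^{-d-2}$ and $e^{-c\sqrt N}\le\tau^\kappa$. For any $F$-invariant probability $\nu$, with $v_i=K^iv$, we have the telescoping sum
\begin{equation}\label{eq:telescope}
\nu(v)=\nu(K^Nv)+\sum_{i<N}\nu(v_i\circ F-v_i\circ f).
\end{equation}

\subsection{Comparing Two Gibbs $u$-States}

We use the norms with parameter $n=N$. We show by induction on $a\le\kappa$ that
\begin{equation}\label{eq:induction}
|\nu(v)-\nu'(v)|\le CN^C\tau^a\|v\|_{(a)}\qquad(v\in C^{k+a}).
\end{equation}
The case $a=0$ is lemma~\ref{pairing}.

Let $a\ge1$, and subtract \eqref{eq:telescope} for $\nu'$ from \eqref{eq:telescope} for $\nu$. The first term becomes $(\nu-\nu')(PK^Nv)$. It satisfies the required bound by \eqref{eq:scale} and lemma~\ref{pairing}. For the other terms use Taylor's formula, with multi-indices $I$:
\begin{align*}
v_i\circ F-v_i\circ f={}&\sum_{0<|I|<a}\frac{\tau^{|I|}}{I!}\,X^I\,K\partial^Iv_i\\
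&+\tau^a\sum_{|I|=a}\frac a{I!}\int_0^1(1-s)^{a-1}X^I\,(\partial^Iv_i)\circ(f+s\tau X)\,ds.
\end{align*}
By theorem~\ref{step}(a), $\|v_i\|_{(a)}\le e^\Theta\|v\|_{(a)}$ for $i<N$. So \eqref{eq:scale} gives
\[
\|\partial^Iv_i\|_{(a-|I|)}\le CN^C\|v\|_{(a)},
\]
and by theorem~\ref{step}(c) the function $X^IK\partial^Iv_i$ satisfies the same bound.

We estimate the terms in the first line by the case $a-|I|$ of \eqref{eq:induction}. We estimate the second line by lemma~\ref{pairing}, for $\nu$ and $\nu'$ separately. Summing over $i<N$ proves \eqref{eq:induction}.

The case $a=\kappa$ gives the bound $C\tau^\kappa|\log\tau|^C\|\varphi\|_{C^r}$. Running the whole argument with $\kappa+1$ in place of $\kappa$ proves (i).

\subsection{Computing the Derivative}

The formula in (ii) is unchanged by a change of coordinates, and by symmetry we may take $\tau>0$. Write $f_\tau=f+\tau X_\tau$. After rescaling $\tau$, we have $\|X_\tau\|_{C^{k+1}}\le1$, and $X_\tau\to X$ uniformly.

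By lemma~\ref{pairing}, \eqref{eq:scale} and \eqref{eq:mu}, we have $\nu_\tau(K^N\varphi)=\mu(\varphi)+o(\tau)$. So \eqref{eq:telescope} reads
\[
\frac{\nu_\tau(\varphi)-\mu(\varphi)}\tau=\sum_{n<N}\int_0^1\!\!\int X_\tau\cdot(\nabla K^n\varphi)\circ(f+s\tau X_\tau)\,d\nu_\tau\,ds+o(1).
\]
For $n_*\le n<N$ we estimate the $n$-th term using the norms with parameter $n$. By lemma~\ref{pairing} and \eqref{eq:scale}, it is at most
\[
Cn^C\|\nabla PK^n\varphi\|_{(0)}\le Cn^Ce^{-c\sqrt n}\|\varphi\|_{C^k}.
\]
The terms with $n<n_*$ are bounded as well. So the sum is dominated by a convergent series which does not depend on $\tau$.

In particular $\nu_\tau\to\mu$ weakly. Hence the $n$-th term converges to $\int X\cdot(\nabla K^n\varphi)\circ f\,d\mu$, and dominated convergence gives (ii). \qed

\appendix
\section{Appendix}

\subsection{Regularities for Theorems~\ref{main} and~\ref{response}}

The integer $p$ is determined by the inequality $8C_2\gamma^p\le1/4$, where $C_2$ and $\gamma$ come from lemmas~\ref{cells} and~\ref{weights}. The choices made in \S~\ref{sec:linear} and \S~\ref{sec:escape} then give
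\[
l=4p+9\kappa+6d+5,\qquad r=8l+5.
\]
For theorem~\ref{main} and theorem~\ref{response}(ii) one can take $\kappa=2$. For theorem~\ref{response}(i), replace $\kappa$ by $\kappa+1$ in these formulas. If $f$ already has the form \eqref{eq:normal}, then \S~\ref{sec:linear} is not needed and $r=l$ is enough. We have made no effort to reduce these numbers.

The neighborhood $\mathcal U$ shrinks as $\kappa$ grows, but it always contains $A$. So for smooth $X$ and $\varphi$, all the physical measures of $A+\tau X$ give $\varphi$ the same integral, up to an error smaller than every power of $\tau$.

\subsection{Two Examples}\label{sec:examples}

Let $A\in SL(4,\Z)$ be the companion matrix of the irreducible polynomial $x^4-x^3-x^2-x+1$. It has real eigenvalues $\vartheta>1$ and $\vartheta^{-1}$, and two eigenvalues of modulus one which are not roots of unity.

If $f$ is $C^1$-close to $A$ and preserves $H$, then $Df|_H$ is hyperbolic. Hence $H=E^s\oplus E^u$ and $f$ is jointly integrable. The derivative of $f$ acts on $\R^4/H$ as $A$ does, so the center exponents of every invariant measure vanish.

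\paragraph{A dissipative example.} Let $y\in U$ have first coordinate equal to one, and put
\[
f(x)=Ax+\varepsilon\sin(2\pi x_1)\,y.
\]
The Jacobian at the fixed point $0$ is $1+2\pi\varepsilon/\vartheta$. So for $\varepsilon\ne0$ the map preserves no continuous volume form and is not $C^1$ conjugate to $A$. For small $\varepsilon$, theorem~\ref{main} gives it a unique physical measure, with zero center exponents and stretched exponential decay of correlations.

\paragraph{An open set of Poisson maps.} An area form on $H$ defines a constant Poisson structure on $\T^4$, with dense symplectic leaves, and $A$ preserves it. Every Poisson diffeomorphism preserves $H$. So in the group of Poisson diffeomorphisms joint integrability is automatic near $A$, and theorem~\ref{main} applies to a full neighborhood of $A$.

\end{document}
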